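\documentclass[fleqn]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}[1]{\medskip\par\noindent\mbox{\bf Proof#1}\ \ }
\newcommand{\done}{\hfill\rule{0.1in}{0.1in}\medskip}

\title{Asymptotically sharp bounds for ratios of Dirichlet eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The best upper bound for the ratio $\lambda_k/\lambda_1$ of Dirichlet eigenvalues, over all bounded open subsets of $\R^d$, is determined asymptotically. It is equivalent to the value for a ball as $k+d\to\infty$. Theorem~\ref{main} shows that the same is true of the relative gap $\lambda_k/\lambda_1-1$, uniformly in the dimension, when $\log k/\log d\to\infty$. This can fail if $k$ grows like a power of $d$. In a fixed dimension, nearly optimal regions converge to a ball in the norm resolvent sense. The proof in high dimensions uses a sharp lower bound for the von Neumann entropy of an operator with a Gaussian kernel, in terms of Fisher information. That bound also gives an explicit lower bound for the heat trace in terms of $\lambda_1$, which contains the Payne--P\'olya--Weinberger inequality and a Faber--Krahn type inequality as its two limiting cases.

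Mathematics classification numbers 35P15, 35P20, 49Q10, 94A17
\end{abstract}

\section{Introduction}
Let $\Omega$ be a nonempty bounded open subset of $\R^d$, $d\geq 2$, and let $\lambda_1(\Omega)\leq\lambda_2(\Omega)\leq\cdots$ be the eigenvalues of its Dirichlet Laplacian, repeated according to multiplicity. Such a set will be called a region. It need not be connected, and no regularity is assumed for its boundary. Let $B$ be the unit ball, and define
\begin{equation}
M_{k,d}=\sup_{\Omega}\frac{\lambda_k(\Omega)}{\lambda_1(\Omega)},
\qquad
B_{k,d}=\frac{\lambda_k(B)}{\lambda_1(B)} .
\end{equation}
We study the size of $M_{k,d}$, that is, how high the $k$th tone of a membrane can be when only its fundamental tone is known.

The problem of bounding such ratios was raised by Payne, P\'olya and Weinberger \cite{ppw}. Ashbaugh and Benguria \cite{ab92} proved that $M_{2,d}=B_{2,d}$. Equality does not hold for general $k$. For example, a suitable rectangle has $\lambda_3/\lambda_1=35/11>B_{3,2}$. Numerical studies of the optimal plane regions are given in \cite{osting} and \cite{antunes}. It was shown in \cite{ab94} that $M_{2^r,d}\leq (B_{2,d})^r$, but this estimate grows faster than the power $k^{2/d}$ which appears in Weyl's law. The correct power was obtained by Cheng and Yang \cite{cy}, who proved
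\begin{equation}
\label{cy_eqn}
\lambda_{k+1}\leq (1+4/d)\,k^{2/d}\lambda_1
\end{equation}
along with some refinements. Other bounds with this power are given in \cite{hermi}, \cite{hh} and \cite{flm}. In each of these the coefficient of $k^{2/d}$ is larger than the coefficient for a ball. Sharp results have recently been obtained for consecutive ratios in the plane \cite{hszz} and for the sum of the first $d$ ratios \cite{sum}. Neither determines the growth of $M_{k,d}$.

The present paper shows that $M_{k,d}/B_{k,d}\to1$, however $k$ and $d$ are related, provided only that $k+d\to\infty$. In particular the optimal asymptotic coefficient in \eqref{cy_eqn} is found in every dimension. In the plane it is $0.6916\ldots$, and it tends to $4/e^2$ as $d\to\infty$. The main difficulty occurs when $k$ is exponential in $d$. Then $\lambda_k$ is comparable to $\lambda_1$, so that Weyl's law does not apply, while the number of trial functions needed is too large for the method of \cite{ppw}. This range is treated by means of an entropy inequality, Theorem~\ref{entropy}.

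The results are stated in Section~\ref{results}. Section~\ref{facts} contains what is needed about entropy, and facts about Dirichlet eigenvalues are collected in Section~\ref{properties}.

\section{Main results}
\label{results}

\subsection{Definitions}
The norm and inner product of $L^2$ are written $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$, and $|A|$ is the Lebesgue measure of $A$. Functions in $H^1_0(\Omega)$ are extended by zero to $\R^d$. The letter $C$ denotes absolute constants, and $C_d$ denotes constants which depend only on $d$. Let $j_{p,m}$ be the $m$th positive zero of the Bessel function $J_p$, and let $\alpha=j_{d/2-1,1}$, so that $\lambda_1(B)=\alpha^2$.

For $\nu\geq1$ define
\begin{equation}
s(\nu)=\frac{\nu+1}{2}\log\frac{\nu+1}{2}-\frac{\nu-1}{2}\log\frac{\nu-1}{2}.
\end{equation}
This is the entropy of the geometric distribution on $\{0,1,\ldots\}$ with mean $(\nu-1)/2$. We have $s(1)=0$, $s(\nu)=\log(e\nu/2)+o(1)$ as $\nu\to\infty$, and
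\begin{equation}
\label{sprime}
s'(\nu)=\tfrac12\log\frac{\nu+1}{\nu-1}>\frac1\nu \quad\text{for }\nu>1.
\end{equation}
Let $\nu_{k,d}\geq1$ be the solution of $d\,s(\nu)=\log k$.

\subsection{Bounds for eigenvalue ratios}

\begin{theorem}
\label{main}
For every $\eps>0$ there is a number $L$, depending only on $\eps$, such that for all $d\geq2$, all $k\geq d^L$ and every region $\Omega\subset\R^d$,
\begin{equation}
\frac{\lambda_k(\Omega)}{\lambda_1(\Omega)}-1\leq(1+\eps)\left(\frac{\lambda_k(B)}{\lambda_1(B)}-1\right).
\end{equation}
\end{theorem}
An example in Section~\ref{examples} shows that $L$ must tend to infinity as $\eps\to0$. Theorem~\ref{main} is proved in Section~\ref{proof_main}, together with the following more explicit estimates.

\begin{theorem}
\label{explicit}
\begin{description}
\item{(i)} For all $d\geq2$ and $k\geq1$,
\[
(1-Cd^{-2/3})\,\nu_{k,d}^2\leq B_{k,d}\leq M_{k,d}\leq(1+Cd^{-1/4})\,\nu_{k,d}^2 .
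\]
\item{(ii)} For fixed $d$ and all sufficiently large $k$,
\[
M_{k,d}\leq\frac{4\,\Gamma(1+d/2)^{4/d}}{\alpha^2}\,k^{2/d}\left(1+C_d\,k^{-2/(5d)}\right).
\]
\end{description}
\end{theorem}
By \eqref{sprime}, $\nu_{k,d}^2<k^{2/d}$ for every $k\geq2$, and $\nu_{k,d}^2/k^{2/d}$ decreases to $4/e^2$ as $k^{1/d}\to\infty$. Thus in high dimensions (i) identifies the function which should replace $k^{2/d}$ in \eqref{cy_eqn}.

\begin{corollary}
\label{ratio}
$M_{k,d}/B_{k,d}\to1$ as $k+d\to\infty$.
\end{corollary}
\pf{}
By (i), the ratio tends to one as $d\to\infty$, uniformly in $k$. For fixed $d$, Weyl's law shows that $B_{k,d}$ is asymptotic to the leading term in (ii).
\done

The next theorem describes the regions which are nearly optimal. Let $G_\Omega$ be the inverse of the Dirichlet Laplacian of $\Omega$, regarded as an operator on $L^2(\R^d)$ which vanishes on $L^2(\Omega^c)$.

\begin{theorem}
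\label{shape}
Fix $d$. Let $\Omega_k$ be regions such that $\lambda_1(\Omega_k)=\lambda_1(B)$ and $\lambda_k(\Omega_k)/\lambda_k(B)\to1$. Then there are points $a_k$ such that $G_{\Omega_k+a_k}\to G_B$ in operator norm. In particular $\lambda_j(\Omega_k)\to\lambda_j(B)$ for each $j$.
\end{theorem}
This is proved in Section~\ref{nearly}. Convergence of optimal shapes to a ball has also been studied under a volume constraint; see \cite{fl} for Riesz means of convex sets.

\subsection{A bound for the heat trace}

\begin{theorem}
\label{heat}
For every region $\Omega\subset\R^d$, every $t>0$ and every $\nu\geq1$,
\begin{equation}
\label{heat_eqn}
\log\sum_j e^{-t\lambda_j(\Omega)}\geq d\,s(\nu)-t\lambda_1(\Omega)\,\nu^2 .
\end{equation}
\end{theorem}
The proof is in Section~\ref{inequality}. Balls show that \eqref{heat_eqn} is asymptotically exact as $d\to\infty$, for each value of $t\lambda_1/d$ (Section~\ref{examples}).

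Taking $\nu=1+2e^{-4t\lambda_1/d}$ in \eqref{heat_eqn} gives $\sum_{j\geq2}e^{-t(\lambda_j-\lambda_1)}\geq(d+o(1))e^{-4t\lambda_1/d}$ as $t\to\infty$. This implies the Payne--P\'olya--Weinberger inequality $\lambda_2\leq(1+4/d)\lambda_1$. Taking $\nu^2=d/(2t\lambda_1)$, letting $t\to0$ and using \eqref{kac} gives $\lambda_1|\Omega|^{2/d}\geq\pi ed/2$. This is the Faber--Krahn inequality with the constant which is asymptotically correct for large $d$.

The optimality proved in this paper is asymptotic. We do not find $M_{k,d}$ for any fixed $k\geq3$, or show that the supremum is attained, and the exponents in the error terms are not claimed to be best possible. We also do not know whether, in a fixed dimension, the ball minimizes the heat trace among regions with given $\lambda_1$.

\section{Entropy facts}
\label{facts}
A density operator is a positive operator $\rho$ with trace one on a separable Hilbert space. Its entropy is $S(\rho)=-\tr\rho\log\rho\in[0,\infty]$. If $(w_j)$ is an orthonormal basis and $f_j\geq0$, the Gibbs variational principle states that
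\begin{equation}
\label{gibbs}
S(\rho)\leq\sum_j f_j\langle w_j,\rho w_j\rangle+\log\sum_j e^{-f_j}.
\end{equation}
The relative entropy is $D(\rho\,\|\,\omega)=\tr\rho(\log\rho-\log\omega)$. It does not increase when the same partial trace is applied to $\rho$ and $\omega$ (\cite{lindblad}). We will use the following standard consequence.

\begin{lemma}
\label{mixture}
Let $m$ be a probability measure, and let $P_y$ and $\beta_y$ be measurable families of density operators, with each $P_y$ of rank one. Let $\omega=\int P_y\otimes\beta_y\,m(dy)$ and $\bar P=\int P_y\,m(dy)$. Then
\[
S(\omega)\geq S(\bar P)+\int S(\beta_y)\,m(dy).
\]
\end{lemma}
\pf{}
We may assume that $S(\omega)<\infty$. Let $\omega_y=P_y\otimes\beta_y$. For $m$-a.e.\ $y$,
\[
-\tr\omega_y\log\omega=S(\beta_y)+D(\omega_y\,\|\,\omega)
\geq S(\beta_y)+D(P_y\,\|\,\bar P)=S(\beta_y)-\tr P_y\log\bar P .
\]
Now integrate with respect to $m$.
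\done

For a probability sequence $p=(p_n)_{n\geq0}$, let
\[
H(p)=-\sum_n p_n\log p_n,\qquad
\delta(p)=\sum_n(n+1)\left(\sqrt{p_n}-\sqrt{p_{n+1}}\right)^2 .
\]
The next lemma is due to Giedke, Wolf, Kr\"uger, Werner and Cirac \cite{giedke}. We include a complete version of their Lagrange multiplier argument.

\begin{lemma}
\label{geometric}
Let $y\in(0,1)$ and $\nu=(1+y^2)/(2y)$. If $H(p)\leq s(\nu)$ then $\delta(p)\geq y$.
\end{lemma}
\pf{}
Let $z=(1-y)/(1+y)$. The geometric sequence $(1-z^2)z^{2n}$ has $H=s(\nu)$ and $\delta=y$. Choose $a>0$ so that
\[
g(x)=2-x-1/x-2a\log x
\]
vanishes at $x=z$. It is enough to show that this geometric sequence minimizes $F=\delta+aH$. As a function of $\log x$, $g$ is strictly concave, with zeros at $x=z$ and $x=1$. Hence $g$ is negative and increasing on $(0,z)$, and positive on $(z,1)$. Also $g'(1)<0$.

Write $c_n=\sqrt{p_n}$, and let $(c_m^*)$ be the nonincreasing rearrangement of $(c_n)$. Whenever $c_m^*>c_{m+1}^*$, let $n(m)$ be the largest $n$ with $c_n\geq c_m^*$. Then $n(m)\geq m$, and the intervals $(c^*_{m+1},c^*_m)$ with $n(m)=n$ are disjoint subintervals of $(c_{n+1},c_n)$. It follows that rearrangement does not increase $\delta$, and it clearly preserves $H$. A nonincreasing sequence satisfies $p_n\leq1/(n+1)$, and so $\sum_{n\geq N}p_n\leq H(p)/\log(N+1)$. Hence there is a tight minimizing sequence, and by Fatou's lemma $F$ attains its minimum, over all probability sequences, at a nonincreasing sequence $p$.

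Every $c_n$ is positive. Otherwise let $n$ be the first index with $c_n=0$, and replace $(c_{n-1},0)$ by $((c_{n-1}^2-t^2)^{1/2},t)$. This changes $F$ by $-2nc_{n-1}t+O(t^2|\log t|)$, which is negative for small $t>0$.

Let $x_n=c_{n+1}/c_n\in(0,1]$. Varying two coordinates at a time shows that
\[
(2n+1)-(n+1)x_n-n/x_{n-1}-2a\log c_n
\]
does not depend on $n$. Here and below, terms with a factor $n$ are omitted when $n=0$. Let $\Delta_n=x_{n+1}-x_n$. Subtracting consecutive equations gives
\begin{equation}
\label{recursion}
(n+2)\Delta_n=g(x_n)+\frac{n\,\Delta_{n-1}}{x_{n-1}x_n}.
\end{equation}
Suppose $x_0<z$. By induction $x_n$ decreases and $\Delta_n\leq g(x_0)/(n+2)$. Then $x_n$ is eventually negative, which is impossible.

Suppose $x_0>z$. By induction $x_n$ is nondecreasing. There is a $\kappa>0$ such that $g(x)\geq\kappa(1-x)$ on $[x_0,1]$. Multiplying \eqref{recursion} by $n+1$ and iterating,
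\[
(n+1)(n+2)\Delta_n\geq\sum_{j=0}^n(j+1)g(x_j)\geq\tfrac12\kappa(n+1)(n+2)(1-x_n).
\]
Thus $\sum_n(1-x_n)\leq(2/\kappa)\sum_n\Delta_n<\infty$, so $c_n$ does not tend to zero. This is also impossible.

Hence $x_0=z$, and \eqref{recursion} gives $x_n=z$ for all $n$.
\done

\section{An entropy inequality}
\label{inequality}
Multiplying a function in $H^1_0(\Omega)$ by a plane wave produces another function in $H^1_0(\Omega)$, with a known increase in energy. If the wave vector is chosen at random, the entropy of the resulting mixture measures how many essentially orthogonal functions have been produced.

Let $u\in H^1(\R^d)$ be real, with compact support and $\|u\|=1$. Let $\xi$ be a centered Gaussian vector in $\R^d$ with covariance $\sigma I$, and let $\rho_\sigma[u]$ be the expectation of the orthogonal projection onto $e^{i\xi\cdot x}u$. Then $\rho_\sigma[u]$ is the density operator with kernel
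\begin{equation}
\label{kernel}
u(x)\,e^{-\sigma|x-y|^2/2}\,u(y),
\end{equation}
and
\begin{equation}
\label{mean_energy}
\E\,\|\nabla(e^{i\xi\cdot x}u)\|^2=\|\nabla u\|^2+d\sigma .
\end{equation}

\begin{theorem}
\label{entropy}
For every such $u$ and every $\sigma\geq0$,
\begin{equation}
\label{entropy_eqn}
S(\rho_\sigma[u])\geq d\,s\!\left(\sqrt{1+d\sigma/\|\nabla u\|^2}\right).
\end{equation}
\end{theorem}
The number $4\|\nabla u\|^2$ is the Fisher information of the density $u^2$. For $d=1$ we will differentiate the entropy with respect to $\sigma$. This is the scheme of Stam \cite{stam}, which was carried over to density operators in \cite{ks}. The derivative will be estimated using consecutive eigenvalues only. Reductions of this kind, for other functionals, occur in \cite{giedke} and \cite{dtg}.

For the next two lemmas let $d=1$, $T=\|u'\|^2$ and $\rho_\sigma=\rho_\sigma[u]$. We regard $\rho_\sigma$ as an operator on $\mathcal K=L^2(\{u\neq0\})$, where multiplication by $x$ is bounded. For $\sigma>0$ it is injective on $\mathcal K$, since $\langle f,\rho_\sigma f\rangle=\E\,|\int uf e^{-i\xi x}dx|^2$. Let $e_0,e_1,\ldots$ be a real orthonormal basis of eigenfunctions, with eigenvalues $p_0\geq p_1\geq\cdots>0$. Each $e_j$ is the product of $u$ and a smooth function, so $e_j\in H^1(\R)$. Define
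\[
X_{jl}=\langle xe_j,e_l\rangle,\qquad
J(\sigma)=\sum_{j<l}X_{jl}^2\,(p_j-p_l)\log(p_j/p_l).
\]

\begin{lemma}
\label{debruijn}
$S(\rho_\sigma)=\int_0^\sigma J(r)\,dr$.
\end{lemma}
\pf{}
By \eqref{kernel}, $\rho_\sigma$ is smooth in $\sigma$ with respect to the trace norm, with derivative $\dot\rho_\sigma=x\rho_\sigma x-\frac12(x^2\rho_\sigma+\rho_\sigma x^2)$. Thus $\langle e_j,\dot\rho_\sigma e_j\rangle=\sum_lX_{jl}^2(p_l-p_j)$.

For $\eps>0$ let $\eta_\eps(p)=\eps\log\eps-(p+\eps)\log(p+\eps)$. This function is analytic near $[0,1]$ and vanishes at zero, so
\[
\frac{d}{d\sigma}\tr\eta_\eps(\rho_\sigma)=\tr\eta_\eps'(\rho_\sigma)\dot\rho_\sigma
=\sum_{j<l}X_{jl}^2\,(p_j-p_l)\log\frac{p_j+\eps}{p_l+\eps}.
\]
As $\eps\searrow0$, the right side increases to $J(\sigma)$, and $\eta_\eps(p)$ increases to $-p\log p$. Since $S(\rho_0)=0$, integration and monotone convergence give the result.
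\done

\begin{lemma}
\label{production}
Let $\sigma>0$, and suppose that $S(\rho_\sigma)=s(\nu)<\infty$. Then
\[
J(\sigma)\geq\frac{\nu\,s'(\nu)}{2(T+\sigma)}.
\]
\end{lemma}
\pf{}
Let $Y_{jl}=\langle e_j',e_l\rangle$. The matrix $X$ is symmetric and $Y$ is antisymmetric. Since $xe_j\in\mathcal K$, we have $1=-2\langle xe_j,e_j'\rangle=-2\sum_lX_{jl}Y_{jl}$. When this is summed over $j\leq n$, the terms with $l\leq n$ cancel. Hence
\begin{equation}
\label{cut}
\sum_{j\leq n<l}|X_{jl}Y_{jl}|\geq\tfrac12(n+1)\quad\text{for all }n\geq0.
\end{equation}
By \eqref{mean_energy} and Bessel's inequality,
\begin{equation}
\label{kinetic}
T+\sigma=\sum_jp_j\|e_j'\|^2\geq\sum_{j<l}(p_j+p_l)Y_{jl}^2 .
\end{equation}
For $a\geq b>0$ let $c(a,b)=((a^2-b^2)\log(a/b))^{1/2}$. Both factors telescope, so the Cauchy--Schwarz inequality gives $c(p_j,p_l)\geq\sum_{n=j}^{l-1}c(p_n,p_{n+1})$. Using Cauchy--Schwarz again, with \eqref{kinetic} and then \eqref{cut},
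\begin{equation}
\label{consecutive}
\sqrt{J(\sigma)(T+\sigma)}\geq\sum_{j<l}|X_{jl}Y_{jl}|\,c(p_j,p_l)
\geq\tfrac12\sum_n(n+1)\,c(p_n,p_{n+1}).
\end{equation}

Let $y_n=(\sqrt{p_n}-\sqrt{p_{n+1}})/(\sqrt{p_n}+\sqrt{p_{n+1}})\in[0,1)$. Then
\[
c(p_n,p_{n+1})=(p_n-p_{n+1})\,h(y_n),\quad\text{where }
h(y)^2=2(1+y^2)\frac{\operatorname{artanh}y}{y}.
\]
We have $h(y)^2=\sum_ma_my^{2m}$ with $a_m>0$. Thus $h$ is the $\ell^2$-norm of a sequence of nonnegative, nondecreasing convex functions, and so $h$ is nondecreasing and convex on $[0,1)$. The weights $w_n=(n+1)(p_n-p_{n+1})$ are nonnegative, with $\sum_nw_n=1$ and $\sum_nw_ny_n=\delta(p)$. By Jensen's inequality the right side of \eqref{consecutive} is at least $\frac12h(\delta(p))$.

Since $\rho_\sigma$ does not have rank one, $\nu>1$. Choose $y\in(0,1)$ with $\nu=(1+y^2)/(2y)$. Lemma~\ref{geometric} gives $\delta(p)\geq y$. By \eqref{sprime}, $s'(\nu)=2\operatorname{artanh}y$, so $h(y)^2=2\nu s'(\nu)$. The lemma follows.
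\done

\pf{ of Theorem~\ref{entropy}}
We may assume $\sigma>0$. Let $d=1$, and suppose that $S(\rho_\sigma)<\infty$, since otherwise there is nothing to prove. For $0<r\leq\sigma$ define $N(r)>1$ by $s(N(r))=S(\rho_r)$. By Lemmas~\ref{debruijn} and~\ref{production}, $N$ is locally absolutely continuous and $(\log N)'\geq1/(2(T+r))$ almost everywhere. Integrating, $N(\sigma)^2\geq1+\sigma/T$. That is,
\begin{equation}
\label{one_dim}
S(\rho_\sigma[u])\geq f(\|u'\|^2),\quad\text{where }f(T)=s\big(\sqrt{1+\sigma/T}\big).
\end{equation}
If $T=\sigma\sinh^2\theta$ with $\theta>0$, then $f'(T)=-\theta/(2\sigma\sinh^3\theta\cosh\theta)$. This is negative and increasing in $\theta$, so $f$ is decreasing and convex.

We now show by induction on $d$ that
\begin{equation}
\label{tensor}
S(\rho_\sigma[u])\geq\sum_{i=1}^df(\|\partial_iu\|^2).
\end{equation}
Let $\mathcal H$ be the $L^2$-space of the centered Gaussian law on $\R$ with variance $\sigma$. For $x\in\R^d$ let $\psi_x\in\mathcal H^{\otimes d}$ be the unit vector $\xi\mapsto e^{i\xi\cdot x}$, and let $P_x$ be the projection onto $\psi_x$. Define $Wg=\int g(x)u(x)\psi_x\,dx$. Then $W^*W=\rho_\sigma[u]$, so this operator has the same entropy as
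\[
\omega[u]=WW^*=\int u(x)^2P_x\,dx .
\]
Write $x=(y,z)\in\R^{d-1}\times\R$. Let $v(y)=\|u(y,\cdot)\|$, and let $u_y=u(y,\cdot)/v(y)$ when $v(y)>0$. Then $v\in H^1(\R^{d-1})$ has compact support, $\|v\|=1$, and $\|\partial_iv\|\leq\|\partial_iu\|$ for $i<d$. Also
\[
\omega[u]=\int P_y\otimes\omega[u_y]\,v(y)^2dy,\qquad
\int\|u_y'\|^2\,v(y)^2dy=\|\partial_du\|^2 .
\]
Lemma~\ref{mixture}, \eqref{one_dim} and Jensen's inequality give $S(\omega[u])\geq S(\omega[v])+f(\|\partial_du\|^2)$. The inductive hypothesis, applied to $v$, now gives \eqref{tensor}. By convexity the right side of \eqref{tensor} is at least $d\,f(\|\nabla u\|^2/d)$, which is \eqref{entropy_eqn}.
\done

\pf{ of Theorem~\ref{heat}}
Let $u_j$ be real orthonormal eigenfunctions for $\Omega$, and let $\rho=\rho_\sigma[u_1]$, where $\sigma=(\nu^2-1)\lambda_1/d$. By \eqref{mean_energy}, $\sum_j\lambda_j\langle u_j,\rho u_j\rangle=\nu^2\lambda_1$. By Theorem~\ref{entropy}, $S(\rho)\geq d\,s(\nu)$. Apply \eqref{gibbs} with $f_j=t\lambda_j$.
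\done

\section{Proof of Theorem~\ref{main}}
\label{proof_main}
In this section $\Omega$ is a region, $\Lambda=\lambda_k(\Omega)$, and $u\geq0$ is a first eigenfunction with $\|u\|=1$.

A lower bound for entropy does not immediately bound an individual eigenvalue, since a small part of the mixture might be spread over a very large number of states of high energy. To exclude this we pass to a subregion of controlled volume.

\begin{lemma}
\label{subregion}
Let $\eps\in(0,1)$ and $T_0=(1+\pi^2/(2d^2))\lambda_1(\Omega)$, and suppose that $T_0<(1-\eps)\Lambda$. Then there is a region $A\subset\Omega$ such that $\lambda_1(A)\leq T_0$ and $|A|\leq4e^{2d}V$, where
\[
V=k\,\Gamma(2+d/2)\,(4\pi/\Lambda)^{d/2}\,\eps^{-1-d/2}.
\]
\end{lemma}
\pf{}
Define $\tau>0$ by $\tau^{-2}=4e^{2d}V$, and let $A=\{x\in\Omega:\ u(x)>\tau\}$. Then $A$ is open and $|A|\leq\tau^{-2}$. Let
\[
\theta=\frac\pi2\min\left(1,\ \frac1d\log^+\frac u\tau\right),\qquad v_1=u\cos\theta,\qquad v_2=u\sin\theta .
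\]
We have $u|\nabla\theta|\leq(\pi/2d)|\nabla u|$. By \eqref{ground},
\[
\|\nabla v_i\|^2\leq\lambda_1(\Omega)\left(\|v_i\|^2+\frac{\pi^2}{4d^2}\right).
\]
Hence $\|\nabla v_i\|^2\leq T_0\|v_i\|^2$ whenever $\|v_i\|^2\geq1/2$.

Suppose that $\|v_1\|^2\geq1/2$. Then $\chi=v_1/(e^d\tau)$ satisfies $0\leq\chi\leq1$ and $\|\chi\|^2\geq2V$. But $\Lambda-T_0>\eps\Lambda$, so Lemma~\ref{waves}(i) gives $\|\chi\|^2\leq V$, a contradiction. Thus $\|v_2\|^2>1/2$. Since $v_2\in H^1_0(A)$, it follows that $\lambda_1(A)\leq T_0$.
\done

\pf{ of Theorem~\ref{explicit}(i)}
The lower bound is contained in Lemma~\ref{ball}. For the upper bound let $\eps=d^{-1/4}$, so that $(1-\eps)^{-1}\leq1+C\eps$. Let $E=(1-\eps)\Lambda$, and let $T_0$ be as in Lemma~\ref{subregion}. If $E\leq T_0$ the bound holds, because $\nu_{k,d}\geq1$.

Otherwise let $A$ be the region given by that lemma. Let $\mu_j$ be its eigenvalues, with real orthonormal eigenfunctions $w_j$. Then $\mu_1\leq T_0<E$, and $\mu_k\geq\Lambda$ since $A\subset\Omega$. Let
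\[
\sigma=(E-\mu_1)/d,\qquad\rho=\rho_\sigma[w_1],\qquad q_j=\langle w_j,\rho w_j\rangle .
\]
The function $e^{i\xi\cdot x}w_1$ is in the domain of the Dirichlet Laplacian of $A$, and
\[
(-\Delta-E)(e^{i\xi\cdot x}w_1)=e^{i\xi\cdot x}\left((|\xi|^2-d\sigma)w_1-2i\,\xi\cdot\nabla w_1\right).
\]
Taking the expected value of the squared norm,
\[
\sum_jq_j(\mu_j-E)^2=2d\sigma^2+4\sigma\mu_1\leq2E^2/d\leq2\Lambda^2/d .
\]
For $j\geq k$ we have $\mu_j-E\geq\eps\mu_j$ and $\mu_j\geq\Lambda$. Hence
\begin{equation}
\label{tail}
\sum_{j\geq k}q_j\leq\sum_{j\geq k}q_j\frac{\mu_j}{\Lambda}\leq\sum_{j\geq k}q_j\frac{\mu_j^2}{\Lambda^2}\leq\frac{2}{d\eps^2}=2d^{-1/2}.
\end{equation}

Let $t=d/(2\Lambda)$. By \eqref{kac} and the bound for $|A|$,
\[
\sum_je^{-t\mu_j}\leq4e^{2d}\,k\,\Gamma(2+d/2)\,(2/d)^{d/2}\,\eps^{-1-d/2}\leq ke^b,
\]
where $b=Cd\log d$. Let $f_j=\log k$ for $j<k$, and $f_j=\log k+b+t\mu_j$ for $j\geq k$. Then $\sum_je^{-f_j}\leq2$. Theorem~\ref{entropy}, \eqref{gibbs} and \eqref{tail} give
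\[
d\,s\big(\sqrt{E/\mu_1}\big)\leq S(\rho)\leq\log(2k)+(2b+d)\,d^{-1/2}\leq d\,s(\nu_{k,d})+C\sqrt d\,\log d .
\]
By \eqref{sprime}, $\sqrt{E/\mu_1}\leq\nu_{k,d}\exp(Cd^{-1/2}\log d)$. Since $\Lambda=E/(1-\eps)$ and $\mu_1\leq T_0$, we obtain $\Lambda\leq(1+Cd^{-1/4})\,\nu_{k,d}^2\,\lambda_1(\Omega)$.
\done

\pf{ of Theorem~\ref{explicit}(ii)}
By scaling we may assume that $\lambda_1(\Omega)=\alpha^2$. Let $c_d=(2\pi)^{-d}|B|$ and
\[
W_k=\left(\frac{k}{c_d|B|}\right)^{2/d}=4\,\Gamma(1+d/2)^{4/d}\,k^{2/d}.
\]
We must show that $\Lambda\leq W_k(1+C_dk^{-2/(5d)})$, and so we may assume $\Lambda\geq W_k$.

For $0<\tau<|B|^{-1/2}$ let $\chi=\min(u/\tau,1)$. The function $(u-\tau)^+=u-\tau\chi$ vanishes outside a set of measure at most $\|\chi\|^2$. Its norm is at least $1-\tau\|\chi\|$, and the norm of its gradient is at most $\alpha$. If $\|\chi\|^2\leq|B|$, the Faber--Krahn inequality \eqref{fk} therefore gives
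\[
\|\chi\|^2\geq|B|\left(1-\tau|B|^{1/2}\right)^d .
\]
This is trivially true if $\|\chi\|^2>|B|$. Also $\|\nabla\chi\|\leq\alpha/\tau$. For large $k$ we can take $\tau=\eps=\Lambda^{-1/5}$ in Lemma~\ref{waves}(ii), and we find
\[
k\geq c_d|B|\,\Lambda^{d/2}\left(1-C_d\Lambda^{-1/5}\right).
\]
Since $\Lambda^{-1/5}\leq C_dk^{-2/(5d)}$, the result follows.
\done

When $\log k=o(d)$, both $M_{k,d}$ and $B_{k,d}$ are close to one, and Theorem~\ref{explicit} is not always precise enough to compare the gaps. In this range polynomials can be used in place of plane waves. Let $K_n=\binom{n+d}{d}$ be the dimension of the space of polynomials of degree at most $n$ on $\R^d$.

\begin{lemma}
\label{polynomial}
Let $1\leq j<d/4$ and $k\leq K_{j-1}$. Then
\[
M_{k,d}-1\leq\frac{4j}{d}\cdot\frac{d+j}{d-4j}.
\]
\end{lemma}
\pf{}
Let $p_1,p_2,\ldots$ be real polynomials which are orthonormal with respect to $u^2dx$, such that for each $n$ the first $K_n$ of them span the polynomials of degree at most $n$. Let $Q_n=\sum_{a\leq K_n}\|u\nabla p_a\|^2$, so that $Q_0=0$. By \eqref{ground},
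\begin{equation}
\label{poly_energy}
\sum_{a\leq K_n}\|\nabla(p_au)\|^2=\lambda_1K_n+Q_n .
\end{equation}
Let $b\leq K_{n-1}<a\leq K_n$. Integration by parts gives
\[
\langle u\,\partial_ip_a,\,p_bu\rangle=-2\langle p_au,\,\partial_i(p_bu)\rangle+\langle p_au,\,u\,\partial_ip_b\rangle ,
\]
and the last term is zero by orthogonality. Square this equation and sum over $a$, $b$ and $i$. Since $\partial_ip_a$ has degree less than $n$, Parseval's identity applies to the sum over $b$ on the left. Using Bessel's inequality for the sum over $a$ on the right, we obtain
\[
Q_n-Q_{n-1}\leq4(\lambda_1K_{n-1}+Q_{n-1}).
\]
(For $n=1$ this gives the classical bound $\sum_{a=2}^{d+1}(\lambda_a-\lambda_1)\leq4\lambda_1$ of \cite{ppw} and \cite{ab93}.) Let $r_n=Q_n/(\lambda_1K_n)$. Since $K_{n-1}/K_n=n/(d+n)$,
\[
r_n\leq\frac{n}{d+n}(5r_{n-1}+4).
\]
It follows by induction that $r_n\leq4n/(d-4n)$ for $n<d/4$.

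By \eqref{poly_energy} and the variational principle for sums of eigenvalues, $\sum_{a\leq K_j}(\lambda_a-\lambda_1)\leq Q_j$. At least $K_j-K_{j-1}=K_jd/(d+j)$ terms in this sum are greater than or equal to $\lambda_k-\lambda_1$. This proves the lemma.
\done

\pf{ of Theorem~\ref{main}}
It is enough to show that $(M_{k,d}-1)/(B_{k,d}-1)\to1$ along any sequence of pairs $(k,d)$ such that $\log k/\log d\to\infty$. The quotient is always at least one. Let $n$ be the least integer with $K_n\geq k$. Since $K_n\leq(d+1)^n$, we have $n\to\infty$. Passing to a subsequence, we may assume that one of the following cases holds.

Suppose that $d$ is constant, or that $d\to\infty$ and $n/d$ is bounded away from zero. By Lemma~\ref{ball}, $B_{k,d}$ is bounded away from one, so the conclusion follows from Corollary~\ref{ratio}.

Suppose that $d\to\infty$ and $n/d\to0$. Lemma~\ref{polynomial} with $j=n+1$ gives $M_{k,d}-1\leq(1+o(1))\,4n/d$. Lemma~\ref{ball} gives $B_{k,d}-1\geq2n/\alpha=(1+o(1))\,4n/d$.
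\done

\section{Nearly optimal regions}
\label{nearly}

\pf{ of Theorem~\ref{shape}}
It suffices to show that every subsequence has a further subsequence along which the conclusion holds. Subsequences will not be relabelled. Call a sequence of real functions $f_k\in H^1_0(\Omega_k)$ admissible if it is bounded in $H^1(\R^d)$. By Weyl's law for $B$, $k/(c_d\lambda_k(\Omega_k)^{d/2})\to|B|$. Apply Lemma~\ref{waves}(ii) to $\chi=\min(|f_k|/\tau,1)$, let $k\to\infty$, and then let $\eps\to0$. This shows that
\begin{equation}
\label{volume}
\limsup_{k\to\infty}\int\min(|f_k|/\tau,1)^2\,dx\leq|B|
\end{equation}
for every admissible sequence and every $\tau>0$.

Let $u_k\geq0$ be a normalized first eigenfunction for $\Omega_k$. If $\tau$ is small, \eqref{volume} gives $\|(u_k-\tau)^+\|\geq1/2$ for large $k$. By \eqref{fk}, $|\{u_k>\tau\}|$ is then bounded away from zero. A bounded sequence in $H^1(\R^d)$ with this property has a subsequence which, after translations, converges weakly to a nonzero limit (\cite{lieb}). Translate the regions accordingly and call the limit $u$. By Rellich's theorem the convergence also holds locally in $L^2$.

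Letting $\tau\to0$ in \eqref{volume} shows that $|\{u>0\}|\leq|B|$. The inequality $-\Delta u_k\leq\alpha^2u_k$ on $\R^d$ passes to the limit, and so $\|\nabla u\|^2\leq\alpha^2\|u\|^2$. Thus equality holds in \eqref{fk}. After one more translation, $u$ is a positive first eigenfunction of $B$.

Let $(f_k)$ be admissible. Applying \eqref{volume} to $\max(|f_k|,u_k)$, with $\tau\leq1$,
\[
\limsup_{k\to\infty}\int_{B^c}\min(|f_k|,1)^2\,dx\leq|B|-\int_B\min(u/\tau,1)^2\,dx .
\]
The right side tends to zero with $\tau$. By the Sobolev inequality $(f_k)$ is bounded in $L^r$ for some $r>2$, so it follows that $\int_{B^c}f_k^2\,dx\to0$. Hence every admissible sequence is relatively compact in $L^2(\R^d)$, and its limit points lie in $H^1_0(B)$. In particular $u_k\to u$ in $L^2$. Since $\|\nabla u_k\|=\alpha=\|\nabla u\|$, we also have $u_k\to u$ in $H^1$.

Now let $h_k\to h$ weakly in $L^2(\R^d)$, with $h_k$ real. The sequence $w_k=G_{\Omega_k}h_k$ is admissible. Let $w\in H^1_0(B)$ be a limit point. For $\varphi\in C_c^\infty(B)$, the functions $(\varphi/u)u_k$ are in $H^1_0(\Omega_k)$ and converge to $\varphi$ in $H^1$. Using them as test functions gives $\langle\nabla w,\nabla\varphi\rangle=\langle h,\varphi\rangle$, so $w=G_Bh$. Since $G_B$ is compact, $\|(G_{\Omega_k}-G_B)h_k\|\to0$. The same argument applies along any subsequence, and every bounded sequence in $L^2$ has a weakly convergent subsequence. Hence $G_{\Omega_k}\to G_B$ in norm.
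\done

The sets $\Omega_k$ need not converge in measure. One can add to $B$ any finite number of disjoint balls whose first eigenvalues exceed $\lambda_k(B)$, without changing $\lambda_1$ or $\lambda_k$.

\section{Examples}
\label{examples}
The examples use the levels assigned to the eigenvalues of a ball in Section~\ref{properties}.

\paragraph*{Indices of polynomial size.}
Fix $n\geq2$, let $d=2m$ be large, and let $k=K_n-K_{n-2}\sim d^n/n!$. This is the number of independent spherical harmonics of degree at most $n$. Hence $B_{k,d}\leq j_{d/2-1+n,1}^2/\alpha^2$, and by \eqref{bessel},
\[
B_{k,d}-1\leq(1+o(1))\,4n/d .
\]
Let $\Omega$ be the product of two $m$-dimensional balls, with radii $1$ and $(1+1/n)^{-1/2}$. Let $\beta=j_{m/2-1,1}\sim d/4$, so that $\lambda_1(\Omega)=(2+1/n)\beta^2$. An eigenvalue of $\Omega$ whose factors have levels $n_1$ and $n_2$ exceeds $\lambda_1(\Omega)$ by at least $2\beta(n_1+(1+1/n)n_2)$. If this quantity is less than $2\beta(n+1)$, then $n_1+n_2\leq n$ and $(n_1,n_2)\neq(0,n)$. There are $K_n-\binom{m+n-1}{n}$ eigenvalues with such levels, and this number is less than $k$ when $d$ is large. Therefore
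\[
\frac{\lambda_k(\Omega)}{\lambda_1(\Omega)}-1\geq\frac{2(n+1)}{(2+1/n)\beta}
=(1+o(1))\,\frac{4n}{d}\left(1+\frac1{2n+1}\right).
\]
Thus no single exponent $L$ in Theorem~\ref{main} can serve for all $\eps$.

\paragraph*{The heat trace of a ball.}
For $\theta>0$ let $\Psi(\theta)=\sup_{\nu\geq1}(s(\nu)-\theta\nu^2)$, a finite convex function. Fix $\theta$, and choose $t$ so that $t\lambda_1(B)=\theta d$. Let $\theta_d=td/4$, so that $\theta_d\to\theta$ as $d\to\infty$ by \eqref{bessel}. There are at most $K_n$ eigenvalues of level $n$, each at least $(d/2+n)^2$. For $0<\theta'<\theta$ and large $d$, \eqref{binomial} gives
\[
\sum_je^{-t\lambda_j(B)}\leq\sum_{n\geq0}K_n\,e^{-d\theta_d(1+2n/d)^2}
\leq e^{d\Psi(\theta')}\sum_{n\geq0}e^{-4n(\theta_d-\theta')}.
\]
Together with Theorem~\ref{heat}, this shows that $d^{-1}\log\sum_je^{-t\lambda_j(B)}\to\Psi(\theta)$.

\section{Dirichlet eigenvalue properties}
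\label{properties}
We first list the standard facts which have been used. A general reference is \cite{henrot}.

Eigenvalues do not decrease when the region is made smaller. Comparison with the heat kernel of $\R^d$ gives
\begin{equation}
\label{kac}
\sum_je^{-t\lambda_j(\Omega)}\leq|\Omega|\,(4\pi t)^{-d/2}.
\end{equation}
If $0\leq v\in H^1(\R^d)$ vanishes outside a set of finite measure $m>0$, the Faber--Krahn inequality states that
\begin{equation}
\label{fk}
\|\nabla v\|^2\geq\alpha^2\,(|B|/m)^{2/d}\,\|v\|^2 .
\end{equation}
For $v\neq0$, equality holds only if $v$ is a first eigenfunction of a ball of measure $m$ (cf.\ \cite{bz}).

A first eigenfunction $u\geq0$ of $\Omega$ is smooth in $\Omega$, and its extension by zero satisfies $-\Delta u\leq\lambda_1u$ on $\R^d$ in the sense of distributions. For $\tau>0$, any Lipschitz function of $u$ which vanishes when $u\leq\tau$ lies in $H^1_0(\{u>\tau\})$. Let $f$ be a polynomial, or let $f=F(u)$, where $F$ is Lipschitz and is constant near $0$ and near $\infty$. Testing the eigenvalue equation with $f^2u$ gives
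\begin{equation}
\label{ground}
\|\nabla(fu)\|^2=\lambda_1\|fu\|^2+\|u\nabla f\|^2 .
\end{equation}

The next lemma uses the method of averaging over plane waves from \cite{kroger} and \cite{laptev}. When $\chi$ is a multiple of the first eigenfunction, (i) is essentially Laptev's bound.

\begin{lemma}
\label{waves}
Let $\Lambda=\lambda_k(\Omega)$ and $c_d=(2\pi)^{-d}|B|$. Let $\chi\in H^1_0(\Omega)$, with $0\leq\chi\leq1$.
\begin{description}
\item{(i)} If $\|\nabla\chi\|^2\leq T\|\chi\|^2$ and $T<\Lambda$, then
\[
k\Lambda\geq\frac{(\Lambda-T)^{1+d/2}}{(4\pi)^{d/2}\,\Gamma(2+d/2)}\,\|\chi\|^2 .
\]
\item{(ii)} For every $\eps\in(0,1)$,
\[
k\geq c_d\,((1-\eps)\Lambda)^{d/2}\left(\|\chi\|^2-\frac{4\|\nabla\chi\|^2}{\eps^2\Lambda}\right).
\]
\end{description}
\end{lemma}
\pf{}
Let $\Pi$ be the projection onto the span of the orthonormal eigenfunctions $u_1,\ldots,u_{k-1}$. For $\xi\in\R^d$ let $f=e^{i\xi\cdot x}\chi$ and $g=f-\Pi f$. Then $\Lambda\|g\|^2\leq\|\nabla g\|^2\leq\|\nabla f\|^2$. By Plancherel's theorem,
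\begin{equation}
\label{plancherel}
(2\pi)^{-d}\int\|\Pi f\|^2\,d\xi=\sum_{j<k}\|\chi u_j\|^2\leq k .
\end{equation}
In case (i), $\Lambda\|\Pi f\|^2\geq\Lambda\|f\|^2-\|\nabla f\|^2\geq(\Lambda-T-|\xi|^2)\|\chi\|^2$. Integrating over $|\xi|^2\leq\Lambda-T$ and using \eqref{plancherel} proves (i).

For (ii), let $|\xi|^2\leq(1-\eps)\Lambda$. Integrating by parts,
\[
\eps\|\nabla g\|^2\leq\int\left(\nabla f\cdot\nabla\bar g-|\xi|^2f\bar g\right)dx
=\int e^{i\xi\cdot x}\,\nabla\chi\cdot(\nabla\bar g-i\xi\bar g)\,dx\leq2\|\nabla\chi\|\,\|\nabla g\| .
\]
Hence $\|\Pi f\|^2=\|\chi\|^2-\|g\|^2\geq\|\chi\|^2-4\|\nabla\chi\|^2/(\eps^2\Lambda)$, and (ii) follows from \eqref{plancherel}.
\done

For $p\geq0$, the zero $j_{p,1}$ is a concave function of $p$ (\cite{elbert}), and $j_{p,1}=p+O(p^{1/3})$ as $p\to\infty$ (Chapter~XV of \cite{watson}). It follows that
\begin{equation}
\label{bessel}
j_{p+1,1}-j_{p,1}\searrow1\ \text{ as }p\to\infty,\qquad
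\alpha=\tfrac d2\left(1+O(d^{-2/3})\right).
\end{equation}
By Sturm's comparison theorem, consecutive positive zeros of $J_p$ differ by more than $2$.

The eigenvalues of $B$ are the numbers $j_{d/2-1+\ell,\,m+1}^2$, for $\ell,m\geq0$, each repeated according to the dimension of the space of spherical harmonics of degree $\ell$. We call $\ell+2m$ the level of such an eigenvalue. The facts just stated show that an eigenvalue of level $n$ is at least $(\alpha+n)^2$, and that $\alpha>d/2$. Since every polynomial is uniquely a sum of terms $|x|^{2m}Y$, with $Y$ homogeneous and harmonic, there are exactly $K_n$ eigenvalues of level at most $n$. By the binomial theorem,
\begin{equation}
\label{binomial}
K_n\leq\frac{(n+d)^{n+d}}{n^nd^d}=\exp\big(d\,s(1+2n/d)\big).
\end{equation}

\begin{lemma}
\label{ball}
Let $n$ be the least integer with $K_n\geq k$. Then
\[
B_{k,d}\geq(1+n/\alpha)^2\geq(1-Cd^{-2/3})\,\nu_{k,d}^2 .
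\]
\end{lemma}
\pf{}
Fewer than $k$ eigenvalues have level less than $n$, so $\lambda_k(B)\geq(\alpha+n)^2$. By \eqref{binomial}, $1+2n/d\geq\nu_{k,d}$. Since $\alpha>d/2$, we have $1+n/\alpha\geq(d/2\alpha)(1+2n/d)$, and \eqref{bessel} completes the proof.
\done

\end{document}
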